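\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sha}{\mathscr{A}}
\newcommand{\shb}{\mathscr{B}}
\newcommand{\shc}{\mathscr{C}}
\newcommand{\shd}{\mathscr{D}}
\newcommand{\shh}{\mathscr{H}}
\newcommand{\shm}{\mathscr{M}}
\newcommand{\shn}{\mathscr{N}}
\newcommand{\Ob}{\mathscr{O}^{\rm b}}
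\newcommand{\tP}{{}^t\!P}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spa}{\vspace{0.5ex}\noindent}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\SSi}{SS}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\hchv}{hypchar}

\begin{document}

\title{Global solvability without global hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be an analytic differential operator with real principal symbol on a non-compact manifold, none of whose bicharacteristics stays over a compact set. We prove that $P$ is surjective on hyperfunctions; that the Cauchy problem on a closed strictly hyperbolic hypersurface is globally solvable in hyperfunctions if and only if no bicharacteristic meets the hypersurface twice; and that $P$ is surjective on real analytic functions if and only if the manifold is pseudoconvex in the sense of Duistermaat and H\"ormander. These results apply to spacetimes with Cauchy horizons or closed timelike curves. We also prove global existence for weakly hyperbolic square systems on causal manifolds whose time function need not be a Cauchy time function.
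\end{abstract}

\tableofcontents

\section*{Introduction}

Since Leray~\cite{Le53}, the global theory of linear hyperbolic equations has rested on global hyperbolicity. In the analytic category, Jubin and Schapira~\cite{JS16} proved that the Cauchy problem for a hyperbolic system is globally well posed in hyperfunctions on any causal manifold with a Cauchy time function (see also the survey~\cite{Sc26}). They deduced that on a globally hyperbolic analytic spacetime $M$, a wave-type operator is surjective on the space $\shb(M)$ of hyperfunctions and on the space $\sha(M)$ of analytic functions.

Many basic spacetimes, such as anti-de Sitter space or the extended Kerr solution, are not globally hyperbolic. We show that existence does not depend on this hypothesis, nor on any causality condition. Assuming only that no light ray is imprisoned in a compact set, we find the exact conditions which replace it. The result holds for operators of any order.

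Let $M$ be a connected non-compact real analytic manifold of dimension at least $2$, and let $P$ be a scalar differential operator of order $m\geq1$ with analytic coefficients and real principal symbol. We call $P$ \emph{non-trapping} if no maximal bicharacteristic stays over a compact set. Following~\cite{DH72}, we call $M$ \emph{pseudoconvex} for $P$ if, for each compact set $K$, the bicharacteristic arcs with both ends over $K$ stay over a fixed compact set.

\begin{main}
Assume that $P$ is non-trapping.
\begin{enumerate}[{\rm(1)}]
\item One has $P\shb(M)=\shb(M)$.
\item Let $N$ be a closed analytic hypersurface along which $P$ is strictly hyperbolic, and let $v$ be an analytic vector field near $N$, transversal to $N$. The problem
\[
Pu=0\ \text{ on }M,\qquad (u,vu,\dots,v^{m-1}u)|_N=h
\]
has a solution $u\in\shb(M)$ for every $h\in\shb(N)^m$ if and only if no bicharacteristic meets $N$ twice.
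\item One has $P\sha(M)=\sha(M)$ if and only if $M$ is pseudoconvex for $P$.
\end{enumerate}
\end{main}

For instance, on an analytic spacetime without imprisoned light rays, every wave on the Cauchy development of a closed acausal analytic spacelike hypersurface extends across the Cauchy horizons, as a hyperfunction solution on the whole spacetime. This is false for distributions, even when the wave is analytic (Example~\ref{exa:dist}).

Let us compare with earlier work. Cordaro and Tr\'epreau~\cite{CT98}, continuing work of Schapira, deduced solvability in hyperfunctions on \emph{relatively compact} open sets from analytic regularity for the transposed operator; see also~\cite{Wa06}. Surjectivity on analytic functions is a problem going back to De Giorgi and Cattabriga~\cite{DC71}, and it can fail for constant coefficients on $\R^3$~\cite{Pi73}. For constant coefficients it was characterized by H\"ormander~\cite{Ho73} on convex sets, and by Langenbruch~\cite{La04} on arbitrary open sets in terms of elementary solutions. Kawai~\cite{Kaw72} obtained sufficient conditions of bicharacteristic convexity on bounded domains, by means of elementary solutions which are singular along half-bicharacteristics; see also~\cite{Kan87}. Assertion~(3) is the analytic counterpart of the theorem of Duistermaat and H\"ormander~\cite[\S6.3]{DH72} that pseudoconvexity characterizes surjectivity on distributions modulo smooth functions. To our knowledge, none of the three assertions was known for general operators of real principal type on a manifold.

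In {\bf Section~1} we recall what we need about analytic functions and microfunctions.

In {\bf Section~2} we prove that for \emph{any} matrix of analytic differential operators, solvability in hyperfunctions on relatively compact open sets implies global solvability (Theorem~\ref{th:global}). Thus hyperfunctions require no analogue of the $P$-convexity of Malgrange~\cite{Ma56}. One may moreover prescribe the support. Combining this with the microlocal theory of sheaves, we obtain global existence for weakly hyperbolic square systems on causal manifolds (Theorem~\ref{th:causal}). Combining it with the method of~\cite{CT98}, we obtain (1) and~(2).

In {\bf Section~3} we prove (3). For the sufficiency we use Kawai's idea and, as in~\cite{La04}, a Mittag-Leffler argument of Palamodov--Retakh type. For the necessity we transfer a microlocal obstruction from $M\times\R/2\pi\Z$ to $M$ by Fourier series. In both directions, uniform bounds on complex neighborhoods come from qualitative statements with one more variable.

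In {\bf Section~4} we specialize to Lorentzian manifolds and give examples.

\section{Analytic functions and microfunctions}

\subsection{Notation and background}

Throughout, $M$ is a connected, non-compact, second countable real analytic manifold of dimension $n\geq2$, and $X$ is a complexification of $M$. Differential operators have analytic coefficients. We fix a positive analytic density on $M$ and denote by $\tP$ the transpose of $P$. We write $U\Subset V$ if $\ol U$ is compact and contained in $V$.

Let $\pi\colon S^*M\to M$ be the cosphere bundle. We denote by $\sha$, $\shb$ and $\shc$ the sheaves of analytic functions, hyperfunctions and microfunctions, by $\spec\colon\shb\to\pi_*\shc$ the canonical morphism, and by $\WF(u)=\supp\spec(u)$ the analytic wave front set. The following facts hold on any analytic manifold (see~\cite{SKK73,Gr58}).
\begin{enumerate}[{\rm(H1)}]
\item The sheaves $\shb$ and $\shc$ are flabby. In particular, a section supported by a finite union of closed sets is a sum of sections supported by these sets. The sheaf $\sha$ has no higher cohomology on open or compact sets, and the sequence $0\to\sha(U)\to\shb(U)\to\shc(S^*U)\to0$ is exact for every open set $U$.
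\item For $K$ compact, $\sha(K)=\Gamma(K;\sha)$ is the inductive limit of the Banach spaces $\Ob(V)$ of bounded holomorphic functions on the complex neighborhoods $V$ of $K$. It is a DFS space: a bounded set comes from a bounded subset of some $\Ob(V)$ and is relatively sequentially compact. The global analytic functions are dense in $\sha(K)$. The dual of $\sha(K)$ is the reflexive Fr\'echet space $\shb_K$ of hyperfunctions supported by $K$.
\item Products, restrictions and proper integrals of hyperfunctions are defined under the usual conditions on wave front sets, and they satisfy the usual estimates and identities.
\end{enumerate}
We say that $\shh\subset\sha(L)$ is \emph{bounded at} $x\in L$ if its image in $\sha(\{x\})$ is bounded.

\begin{lemma}\label{le:bounded}
Let $L$ be compact and let $\shh\subset\sha(L)$.
\begin{enumerate}[{\rm(a)}]
\item If $L$ is a finite union of compact sets $L_i$ and $\shh$ is bounded in each $\sha(L_i)$, then $\shh$ is bounded in $\sha(L)$.
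\item If $\shh$ is bounded at $x$ and $L$ is locally connected at $x$, then $\shh$ is bounded in $\sha(L')$ for some compact neighborhood $L'$ of $x$ in $L$.
\item If $\sum_jh_j(x)s^j$ is the Taylor series in $s$ of a function analytic near $L\times\{0\}$, then $(h_j/j!)_j$ is bounded in $\sha(L)$. If every sequence in $\shh$ arises in this way, then $\shh$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) One has $\shb_L=\sum_i\shb_{L_i}$, and weakly bounded sets are bounded.

\spa
(b) The germs at $x$ extend to a bounded subset of some $\Ob(V)$. By analytic continuation, these extensions agree with the given sections on any connected neighborhood of $x$ in $L\cap V$.

\spa
(c) By Cauchy's inequalities, $\|h_j\|_{\Ob(V)}\leq C^{j+1}$ for some $V$ and $C$. If a continuous seminorm were unbounded on $\shh$, we could choose $h_j\in\shh$ of seminorm at least $j\cdot j!$.
\end{proof}

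We shall use the following criterion~\cite[26.1]{MV97}.
\begin{equation}\label{eq:surj}
\parbox{0.85\textwidth}{A continuous linear map of Fr\'echet spaces is surjective if and only if the inverse image of each bounded set by its transpose is bounded.}
\end{equation}

\subsection{Bicharacteristics}

Let $P$ be a scalar operator of order $m\geq1$ with real principal symbol $p$, and let $\Sigma=\{p=0\}\subset S^*M$. After multiplication by a positive homogeneous function, the Hamiltonian field $H_p$ induces a vector field on $S^*M$. Its maximal orbits in $\Sigma$ are the \emph{bicharacteristics}.

\begin{definition}
\begin{enumerate}[{\rm(a)}]
\item An operator $P$ as above is \emph{non-trapping} if no bicharacteristic is relatively compact.
\item For $K\subset M$ compact, $\widehat K$ is the closure of the union of $K$ and of the projections of all bicharacteristic arcs with both ends over $K$. The manifold $M$ is \emph{pseudoconvex} for $P$ if $\widehat K$ is compact for every compact $K$.
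\end{enumerate}
\end{definition}

Assume that $P$ is non-trapping. Then there are no stationary or periodic orbits. Hence $H_p$ is nowhere proportional to the radial field on $\Sigma$, and bicharacteristics are injective curves. Moreover, no half-bicharacteristic is relatively compact, since its limit set would contain a whole bicharacteristic. The operator $\tP$ has the same bicharacteristics as $P$.

We also let $P$ act on $M\times M'$, where $M'$ is an analytic manifold, possibly a point. We then work in the open subset $\{\xi\neq0\}$ of $S^*(M\times M')$, where the bicharacteristics are the curves $(x(t),y;\xi(t),\eta)$ with $(y;\eta)$ fixed.

\begin{lemma}\label{le:micro}
Let $P$ be non-trapping.
\begin{enumerate}[{\rm(a)}]
\item The operator $P$ is invertible on $\shc$ where $p\neq0$. The support of a microfunction solution of $Pw=0$ on an open set is a union of maximal bicharacteristic arcs of this open set.
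\item Near a characteristic point $\rho$ there is a microfunction solution of $Pw=0$ whose support is the bicharacteristic arc through $\rho$.
\item Let $\sigma$ be a compact bicharacteristic arc with ends $\rho,\rho'$, and let $W$ and $W'$ be neighborhoods of $\sigma$ and $\rho'$. There is a neighborhood $W_0$ of $\rho$ such that each $f\in\Gamma_c(W_0;\shc)$ can be written $f=Pe+f'$ with $e\in\Gamma_c(W;\shc)$ and $f'\in\Gamma_c(W';\shc)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a characteristic point, a quantized contact transformation and multiplication by invertible microdifferential operators reduce $P$ to $\partial_1$. For this and for (a), see~\cite[Ch.~III, \S2.1]{SKK73}. For (b), take in the model a hyperfunction independent of $x_1$ whose wave front set, in the other variables, is a single point.

If (c) holds for two consecutive arcs, it holds for their union. We may therefore assume that $P=\partial_1$ and that $\sigma$ is obtained by translating $\rho$ by $se_1$, with $s$ between $0$ and $a$. Represent $f$ by a hyperfunction, and set $e=\int_0^af(x-se_1)\,ds$ and $f'=f(x-ae_1)$. Then $f=\partial_1e+f'$, and $\WF(e)$ is contained in the union of the corresponding translates of $\WF(f)$.
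\end{proof}

\section{Global solutions in hyperfunctions}

\subsection{From relatively compact sets to the whole manifold}

In this subsection, $P$ is an arbitrary matrix of differential operators. We omit the sizes of vectors from the notation.

\begin{definition}
A closed subset $Z$ of $M$ is \emph{admissible} if it is locally connected and has no compact connected component.
\end{definition}

In particular, $M$ is admissible.

\begin{lemma}\label{le:support}
Let $Z$ be admissible and let $K\subset Z$ be compact. There is a compact set $K'\supset K$ such that any section of $\sha$ on $Z\setminus K$ which vanishes outside some compact subset of $Z$ vanishes outside $K'$.
\end{lemma}

\begin{proof}
By analytic continuation, such a section vanishes on each component of $Z\setminus K$ which is not relatively compact. Let $O$ be a relatively compact open neighborhood of $K$ in $Z$. A relatively compact component of $Z\setminus K$ has a boundary point in $K$, since otherwise it would be a compact component of $Z$. Hence it is contained in $O$ or it meets the compact set $\partial O$. The components are open, so only finitely many meet $\partial O$. Therefore the union of the relatively compact components is relatively compact.
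\end{proof}

\begin{theorem}\label{th:global}
Let $Z$ be admissible. Then $P$ is surjective on $\Gamma_Z(M;\shb)$ if and only if it is surjective on $\Gamma_Z(U;\shb)$ for every open set $U\Subset M$.
\end{theorem}

\begin{proof}
The condition is necessary since $\Gamma_Z\shb$ is flabby. Let us prove that it is sufficient.

\spa
(i) Choose open sets $\varnothing=U_0\Subset U_1\Subset\cdots$ with union $M$, and set
\[
R_k=Z\cap(\ol U_{k+1}\setminus U_k),\qquad S_k=Z\cap\partial U_k\qquad(k\geq0).
\]
Then $S_0=\varnothing$ and $R_{k-1}\cap R_k=S_k$. Consider the map of Fr\'echet spaces
\[
T\colon\prod_k\shb_{R_k}\times\prod_k\shb_{S_k}\to\prod_k\shb_{R_k},\qquad T(u,s)=(Pu_k+s_k-s_{k+1})_k.
\]
By flabbiness, each $f\in\Gamma_Z(M;\shb)$ is a locally finite sum $\sum f_k$ with $f_k\in\shb_{R_k}$. If $T(u,s)=(f_k)_k$, then $P(\sum u_k)=f$. It is thus enough to prove that $T$ is surjective.

\spa
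(ii) For each $l$, the map
\[
T_l\colon\prod_{k<l}\shb_{R_k}\times\prod_{k\leq l}\shb_{S_k}\to\prod_{k<l}\shb_{R_k}
\]
given by the same formula is surjective. Indeed, given $(f_k)_{k<l}$, solve $Pu=\sum f_k$ in $\Gamma_Z(U_l;\shb)$. Extend $u$ with support in $Z\cap\ol U_l$, and write $u=\sum_{k<l}u_k$ with $u_k\in\shb_{R_k}$. The elements $g_k=f_k-Pu_k\in\shb_{R_k}$ have their sum supported by $S_l$. Hence, for $k\leq l$, the hyperfunction $s_k=-\sum_{j<k}g_j$ vanishes on $U_k$. It is supported by $Z\cap\ol U_k$, so it belongs to $\shb_{S_k}$. Finally, $s_k-s_{k+1}=g_k$.

\spa
(iii) The transpose of $T$ is defined on $\bigoplus_k\sha(R_k)$ by
\[
{}^tT(h)=\bigl((\tP h_k)_{k\geq0},\ (h_k|_{S_k}-h_{k-1}|_{S_k})_{k\geq1}\bigr).
\]
Let $\shh$ be a set such that ${}^tT(\shh)$ is bounded. A bounded subset of a direct sum lies in a finite partial sum. Hence there is $k_0$ such that, for each $h\in\shh$, the $h_k$ with $k\geq k_0$ glue to a section of $\sha$ on $Z\setminus U_{k_0}$. This section vanishes outside a compact set. By Lemma~\ref{le:support} there is $l$, independent of $h\in\shh$, such that $h_k=0$ for $k\geq l$. On such elements ${}^tT$ coincides with ${}^tT_l$. By (ii) and~\eqref{eq:surj}, $\shh$ is bounded. By~\eqref{eq:surj} again, $T$ is surjective.
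\end{proof}

Let $Z$ be admissible, let $U\Subset U'\Subset M$ be open and set $L=Z\cap\ol{U'}$. We call $\shh\subset\sha(L)$ a \emph{test family} if $\tP\shh$ is bounded in $\sha(L)$ and $\shh$ is bounded in $\sha(L\setminus U)$. The next lemma is a version with supports of the duality argument of~\cite{CT98}.

\begin{lemma}\label{le:test}
A test family which is bounded at each point of $Z\cap U$ is bounded in $\sha(L)$. If all test families are bounded in $\sha(L)$, then $P$ is surjective on $\Gamma_Z(U;\shb)$.
\end{lemma}

\begin{proof}
Such a family is bounded at each point of the compact set $Z\cap\ol U$, and $L$ is locally connected at these points. The first assertion follows from Lemma~\ref{le:bounded}~(a) and~(b). If all test families are bounded, the map $\shb_L\times\shb_{L\setminus U}\to\shb_L$, $(u,s)\mapsto Pu+s$, is surjective by~\eqref{eq:surj}. It remains to note that each element of $\Gamma_Z(U;\shb)$ extends to an element of $\shb_L$.
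\end{proof}

\subsection{Hyperbolic systems on causal manifolds}

Let $P$ be a square matrix of size $r$, and let $\shm=\shd_X^r/\shd_X^r P$. We denote by $\hchv(P)\subset T^*M$ the hyperbolic characteristic variety of $\shm$~\cite[\S3.2]{JS16}. It is a closed conic set, invariant by the antipodal map, and it depends only on the characteristic variety of $\shm$. It contains the microsupport of the complex of analytic solutions of $\shm$. If $P$ is scalar, a covector is outside $\hchv(P)$ as soon as $p(x;\nu+\sqrt{-1}\eta)\neq0$ for all $(x;\nu)$ near it and all real $\eta$. We denote by $\theta^\circ$ the polar of a cone $\theta$.

\begin{lemma}\label{le:cone}
Let $W\subset\R^n$ be a chart and let $\theta\subset\R^n$ be a closed convex cone such that $\hchv(P)\cap(W\times\theta^\circ)\subset T^*_MM$. Let $\ell$ be a non-zero linear form, positive on $\theta\setminus\{0\}$. Let $x\in W$ and $\delta>0$, set
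\[
\Delta=\{y\in x+\theta;\ \ell(y-x)\leq\delta\},\qquad Q=\{y\in\Delta;\ \ell(y-x)=\delta\},
\]
and assume that $\Delta\subset W$. If $\shh\subset\sha(\Delta)$ is bounded in $\sha(Q)$ and $\tP\shh$ is bounded in $\sha(\Delta)$, then $\shh$ is bounded in $\sha(\Delta)$.
\end{lemma}

\begin{proof}
Since $(x;\ell)\notin\hchv(P)$, the module $\shm$ is a torsion module and $P$ is injective on $\shd_X^r$. Hence the module associated with $\tP$ is the dual of $\shm$, up to a shift, and has the same characteristic variety~\cite{Ka03}. The complex $F=(\sha\xrightarrow{\tP}\sha)$ therefore satisfies $\SSi(F)\subset\hchv(P)$.

By~\cite[Prop.~5.4.14]{KS90}, one has $\SSi(F_{x+\theta})\subset\SSi(F)+W\times\theta^\circ$ over $W$. This set does not contain $-\ell$ in any fibre, because $-\ell-\theta^\circ\subset-\theta^\circ\setminus\{0\}$. The microlocal Morse lemma~\cite[Cor.~5.4.19]{KS90} gives $\mathrm{R}\Gamma_c(\Delta\setminus Q;F)\simeq0$, that is, $\mathrm{R}\Gamma(\Delta;F)\simeq\mathrm{R}\Gamma(Q;F)$. By (H1), the sequence
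\[
0\to\sha(\Delta)\to\sha(\Delta)\times\sha(Q)\to\sha(Q)\to0,
\]
with maps $h\mapsto(\tP h,h|_Q)$ and $(g,k)\mapsto g|_Q-\tP k$, is exact. The first map is thus an injective map of DFS spaces with closed range, hence a topological embedding.
\end{proof}

Let $(M,\gamma)$ be a causal manifold in the sense of~\cite{JS16}: $\gamma\subset TM$ is an open convex cone with nonempty fibres. A set $Z$ is a \emph{$\gamma$-set} if $W\cap((Z\cap W)+\theta')\subset Z$ whenever $W$ is a convex chart and $\theta'$ is an open convex cone with $W\times\theta'\subset\gamma$ (see~\cite[\S1.3]{JS16}). By a \emph{time function} we mean a smooth function $q$ such that $dq>0$ on $\gamma$. No properness is required.

\begin{theorem}\label{th:causal}
Assume that each relatively compact open subset of $(M,\gamma)$ has a time function. Let $P$ be a square matrix with $\hchv(P)\cap\gamma^\circ\subset T^*_MM$. Then $P$ is surjective on $\Gamma_Z(M;\shb)$ for every closed $\gamma$-set $Z$, and in particular on $\shb(M)$.
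\end{theorem}

\begin{proof}
Near a boundary point, $Z$ is the epigraph of a Lipschitz function, so $Z$ is locally connected. A time function has no local maximum on $Z$, so $Z$ has no compact component. By Theorem~\ref{th:global} and Lemma~\ref{le:test}, we have to show that a test family $\shh$ is bounded at each point of $Z\cap U$.

By Lemma~\ref{le:bounded}~(b), the points of $Z\cap\ol U$ at which $\shh$ is not bounded form a compact set, and this set is contained in $U$. Suppose that it is nonempty. Let $q$ be a time function on $U'$, and let $x$ be a point where $q$ reaches its maximum on this set.

Choose a chart at $x$ in which $q$ is linear. The closed convex cones $\theta$ with $\theta\setminus\{0\}\subset\gamma_x$ form a directed family, and the intersection of their polars is $\gamma_x^\circ$. By compactness, one of these polars meets $\hchv(P)_x$ at most at $0$. For this $\theta$, the hypotheses of Lemma~\ref{le:cone} hold with $\ell=q$ and with $W$ and $\delta$ small, and $\Delta\subset Z\cap U$. By the choice of $x$, the family $\shh$ is bounded at each point of $Q$, hence in $\sha(Q)$ by Lemma~\ref{le:bounded}. By Lemma~\ref{le:cone} it is bounded at $x$, a contradiction.
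\end{proof}

\begin{corollary}\label{cor:causal}
Let $P$ be as in Theorem~\ref{th:causal}, let $q$ be a time function on $M$, and assume that $N=q^{-1}(0)$ is analytic. Then the Cauchy problem for $Pu=0$, with arbitrary hyperfunction data on $N$, has a solution on $M$.
\end{corollary}

\begin{proof}
There is a solution near $N$ by~\cite[\S3.2]{JS16}. Extend it to $\tilde u\in\shb(M)$. Then $P\tilde u=f_++f_-$ with $\supp f_\pm\subset\{\pm q>0\}$. Applying Theorem~\ref{th:causal} to $\pm\gamma$, we solve $Pu_\pm=f_\pm$ with $\supp u_\pm\subset\{\pm q\geq0\}$. By Holmgren's theorem, $u_\pm$ vanishes near $N$. Take $u=\tilde u-u_+-u_-$.
\end{proof}

\subsection{The Cauchy problem for non-trapping operators}

From now on, $P$ is a scalar non-trapping operator. It is \emph{strictly hyperbolic} at a covector $(x;\nu)$ if $p(x;\nu)\neq0$ and $\tau\mapsto p(x;\xi+\tau\nu)$ has $m$ distinct real roots for each real $\xi\notin\R\nu$. This is an open condition, and it implies that $(x;\nu)\notin\hchv(P)$. We say that $P$ is strictly hyperbolic along a hypersurface if it is so at the non-zero conormal vectors.

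\begin{proposition}\label{pro:domain}
Let $Z\subset M$ be a closed domain with smooth, possibly empty, boundary and without compact component. Assume that $P$ is strictly hyperbolic along $\partial Z$, and that each point of $\Sigma$ over $\Int Z$ is the origin of a half-bicharacteristic lying over $\Int Z$. Then $P$ is surjective on $\Gamma_Z(M;\shb)$. In particular, $P\shb(M)=\shb(M)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th:global} and Lemma~\ref{le:test}, we have to show that a test family $\shh$ is bounded in $\sha(L)$.

\spa
(i) Assume first that $\sup_L|h|\leq1$ for all $h\in\shh$. Set $\Omega=U'\cap\Int Z$. Let $(h_j)$ be a sequence in $\shh$, and for $c\in\ell^1$ set $h_c=\sum c_jh_j$. Then $h_c$ is continuous on $\Omega$ and analytic on $\Omega\setminus\ol U$, and $\tP h_c$ is analytic on $\Omega$. A half-bicharacteristic which starts over $\Omega$ and lies over $\Int Z$ must leave $U'$, and it passes over $\Omega\setminus\ol U$ before doing so. By Lemma~\ref{le:micro}~(a), $h_c$ is analytic on $\Omega$. For a closed ball $B\subset\Omega$, the map $\ell^1\to\sha(B)$, $c\mapsto h_c$, has a closed graph, so it is continuous and $(h_j)$ is bounded in $\sha(B)$. Hence $\shh$ is bounded at each point of $\Omega$.

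Near $x\in U\cap\partial Z$, choose a chart in which $Z=\{x_n\geq0\}$. Apply Lemma~\ref{le:cone} with $\ell=x_n$ and $\theta=\{x_n\geq\varepsilon|(x_1,\dots,x_{n-1})|\}$, for $\varepsilon$ and $\delta$ small. Since $Q\subset\Omega$, the family $\shh$ is bounded at $x$. By Lemma~\ref{le:test}, it is bounded in $\sha(L)$.

\spa
(ii) It remains to exclude that $a_j=\sup_L|h_j|\to\infty$ for a sequence in $\shh$. In that case, by (i), a subsequence of $(h_j/a_j)$ converges in $\sha(L)$. Its limit $h$ satisfies $\sup_L|h|=1$ and vanishes in $\sha(L\setminus U)$. By analytic continuation, the support of the section $h$ is open and closed in $L$. It is contained in $U$, so it is a nonempty compact open subset of $Z$. This contradicts the hypothesis on $Z$.
\end{proof}

Let $N$ and $v$ be as in the Main Theorem.

\begin{lemma}\label{le:lens}
Each neighborhood of $N$ contains an open neighborhood $W$ with smooth boundary such that $P$ is strictly hyperbolic along $\partial W$, and each point of $\Sigma$ over $\ol W$ is joined to a point over $N$ by a bicharacteristic arc lying over $\ol W$.
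\end{lemma}

\begin{proof}
Identify a neighborhood of $N$ with a neighborhood of $N\times\{0\}$ in $N\times\R$, with variables $(y,t)$, and fix a complete Riemannian metric on $N$. Choose a continuous function $\varepsilon_0>0$ on $N$ such that $W_0=\{|t|\leq\varepsilon_0(y)\}$ is closed in $M$ and lies in the given neighborhood. Take it so small that, on $W_0$, the operator $P$ is strictly hyperbolic at $dt+\eta$ for all $\eta\in T^*_yN$ with $|\eta|\leq\varepsilon_0(y)$. Since the roots are simple, $H_pt\neq0$ on $\Sigma$ over $W_0$. There the bicharacteristics are parametrized by $t$, and $|dy/dt|\leq c(y)$ for a continuous function $c>0$.

Using a partition of unity, choose a smooth function $\varepsilon$ with
\[
0<\varepsilon<\varepsilon_0,\qquad|d\varepsilon|\leq\min\bigl(\varepsilon_0,1/(2c)\bigr),\qquad\varepsilon(y)\max_{d(y,y')\leq1}c(y')<1,
\]
and set $W=\{|t|<\varepsilon(y)\}$. Then $P$ is strictly hyperbolic along $\partial W$. Follow a bicharacteristic from a point over $\ol W$ in the direction of decreasing $|t|$. The function $\varepsilon(y)-|t|$ increases, and $y$ stays within distance $1$ of its initial value. Hence the curve reaches $t=0$ without leaving $\ol W$.
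\end{proof}

By the local theory (\cite{BS73}, \cite[\S3.2]{JS16}), the map $u\mapsto(u,vu,\dots,v^{m-1}u)|_N$ identifies the germs along $N$ of hyperfunction solutions of $Pu=0$ with $\shb(N)^m$. The solution is analytic near any point near which the data are analytic.

\begin{theorem}\label{th:cauchy}
The following conditions are equivalent.
\begin{enumerate}[{\rm(a)}]
\item Each bicharacteristic has at most one point over $N$.
\item For each $f\in\shb(M)$, each hyperfunction solution of $Pu=f$ defined near $N$ coincides near $N$ with a solution defined on $M$.
\item Each element of $\shb(N)^m$ is the Cauchy datum of a solution $u\in\shb(M)$ of $Pu=0$.
\end{enumerate}
If moreover every bicharacteristic meets $N$, these solutions are unique.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). Choose $W$ as in Lemma~\ref{le:lens} inside the domain of the given solution $u_0$, and set $Z=M\setminus W$. Let $\rho\in\Sigma$ lie over $\Int Z=M\setminus\ol W$. If a half-bicharacteristic issued from $\rho$ meets $\ol W$, then it meets $N$, since the arc given by the lemma does not contain $\rho$. By (a), one of the two halves lies over $\Int Z$.

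A compact component of $Z$ would have a boundary point. By strict hyperbolicity, $\Sigma$ would have points over its interior, so a half-bicharacteristic would be relatively compact. Hence there is no such component and Proposition~\ref{pro:domain} applies. Extend $u_0|_W$ to $\tilde u\in\shb(M)$ and solve $Pu_1=f-P\tilde u$ with $\supp u_1\subset Z$. Then $\tilde u+u_1$ is the required solution.

\spa
(b)$\Rightarrow$(c) follows from the local theory.

\spa
(c)$\Rightarrow$(a). Let $\rho\in\Sigma$ lie over $x\in N$. The projection of the bicharacteristic through $\rho$ is transversal to $N$. Hence a short piece of the solution given by Lemma~\ref{le:micro}~(b), extended by zero, defines a solution on $S^*O$ for a small neighborhood $O$ of $x$. By (H1) and the Cauchy--Kowalevski theorem, we get a solution $u_0$ of $Pu_0=0$ near $x$ such that $\rho$ is the only point of $\WF(u_0)$ over $N$. Its Cauchy data are analytic except at $x$. By (H1), some $h\in\shb(N)^m$ is analytic on $N\setminus\{x\}$ and differs from these data near $x$ by analytic functions.

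Let $u$ be a global solution with data $h$. Then $u$ is analytic near $N\setminus\{x\}$ and $u-u_0$ is analytic near $x$, so $\WF(u)\cap\pi^{-1}(N)=\{\rho\}$. Since $\WF(u)$ contains the whole bicharacteristic through $\rho$, this curve has no other point over $N$.

\spa
Finally, if every bicharacteristic meets $N$, a solution of $Pu=0$ which vanishes near $N$ is analytic by Lemma~\ref{le:micro}~(a), hence zero.
\end{proof}

\section{Global solutions in analytic functions}

\begin{theorem}\label{th:analytic}
Let $P$ be non-trapping. Then $P\sha(M)=\sha(M)$ if and only if $M$ is pseudoconvex for $P$.
\end{theorem}

In Subsections~\ref{ss:kernels} and~\ref{ss:suff} we assume that $M$ is pseudoconvex and prove surjectivity. The converse is proved in Subsection~\ref{ss:nec}.

\subsection{Kernels}\label{ss:kernels}

By a \emph{kernel} on an open set $U$ we mean a hyperfunction $E(x,y)$ on $U\times U$ with $\WF(E)\subset\{\xi\neq0,\ \eta\neq0\}$. The kernel of the identity is denoted by $\delta$. For $g\in\Gamma_c(U;\shb)$, the hyperfunction $Eg=\int E(x,y)g(y)\,dy$ is defined. By (H3), a point $(x;\xi)$ lies in $\WF(Eg)$ only if $(x,y;\xi,-\eta)\in\WF(E)$ for some $(y;\eta)\in\WF(g)$. In particular:
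\begin{equation}\label{eq:kernel}
\parbox{0.85\textwidth}{$Eg$ is analytic near $x$ if $g$ is analytic near each point $y$ such that $E$ is not analytic near $(x,y)$.}
\end{equation}

\begin{remark}\label{rem:param}
Let $g(y,s)$ be a hyperfunction depending holomorphically on a parameter $s$ in a disc centered at $0$, that is, $\partial g/\partial\bar s=0$. The covector dual to $s$ vanishes on $\WF(g)$. Hence kernels act on such hyperfunctions (with $y$-support in a fixed compact set), and~\eqref{eq:kernel} remains true, analyticity being understood jointly with $s$. This action preserves the holomorphic dependence and commutes with taking Taylor coefficients at $s=0$. The same holds for differential operators, and for the product with the characteristic function $\one_O$ of an open set near whose boundary $g$ is analytic.

We shall apply this to $g=\sum_jg_js^j$, where $(g_j)$ is a bounded sequence in $L^2$ or in some $\sha(L)$; in the second case $g$ is analytic near $L$. By Lemma~\ref{le:bounded}~(c), statements of analyticity deduced from~\eqref{eq:kernel} then become statements of boundedness.
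\end{remark}

\begin{lemma}\label{le:G}
Let $K_1\subset K_2$ be compact and let $O_1\subset O_2\Subset M$ be open, with $\widehat K_i\subset O_i$. There is a linear map $G$, defined on the hyperfunctions near $\ol O_2$ which are analytic near $\partial O_2$, with values in $\shb(O_2)$, such that:
\begin{enumerate}[{\rm(a)}]
\item $PGf=f$ on $O_2$;
\item for $i=1,2$, if $f$ is analytic on $O_i$, then $Gf$ is analytic near $K_i$, and the same holds with a holomorphic parameter;
\item $G$ maps $\sha(\ol O_2)$ continuously to $\sha(K_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose an open set $U$ with $O_2\Subset U\Subset M$. We first construct a kernel $E$ on $U$ such that
\begin{equation}\label{eq:E}
R=\delta-P_xE\text{ is analytic,}\qquad E\text{ is analytic near }K_i\times(U\setminus O_i)\quad(i=1,2).
\end{equation}
Let $W$ be the open set of points of $S^*(M\times M)$ with $\xi\neq0$ and $\eta\neq0$ which lie over neither of the sets $K_i\times(M\setminus O_i)$. Let $\rho=(y,y;\xi,-\xi)$ with $y\in\ol U$; then $\rho\in W$. We claim that each microfunction $f$ with compact support close enough to $\rho$ satisfies $f=P_xe$ over $U\times U$ for some $e\in\Gamma_c(W;\shc)$.

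This is clear if $p(y;\xi)\neq0$. Otherwise, choose a half-bicharacteristic issued from $(y;\xi)$ as follows. If $y\notin\widehat K_2$, take one which avoids $K_2$. If $y\in\widehat K_2\setminus\widehat K_1$, take one which avoids $K_1$. If $y\in\widehat K_1$, take either one. In all cases its lift $(x(t),y;\xi(t),-\xi)$ stays in $W$, and it reaches a point with $x\notin\ol U$. Lemma~\ref{le:micro}~(c), with $W'=\{x\notin\ol U\}$, proves the claim.

By flabbiness and compactness, $\spec(\delta)$ coincides over $U\times U$ with a finite sum of such microfunctions $f$. Adding the corresponding $e$ and lifting the sum by (H1), we obtain~\eqref{eq:E}.

\spa
(ii) The space $P\sha(M)$ is dense in $L^2(O_2)$. Indeed, let $w\in L^2(O_2)$ annihilate it, and extend $w$ by zero. Then $\tP w=0$. Each bicharacteristic leaves the support of $w$, so $w$ is analytic, hence zero. It follows that the finite sums $\sum(Pa_j)(x)b_j(y)$, with $a_j,b_j\in\sha(M)$, are dense in $L^2(O_2\times O_2)$. Adding $\sum a_j(x)b_j(y)$ to $E$, we may assume that $\|R\|_{L^2(O_2\times O_2)}<1$.

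\spa
(iii) Now $1-R$ is invertible on $L^2(O_2)$. Set $S=R+R(1-R)^{-1}R$, where the inner variables are integrated over $O_2$ and the outer ones range over $U$. Then $S$ is analytic on $U\times U$, and $S=R+RS$. Define
\[
Gf=Eg,\qquad g=\one_{O_2}\bigl(f+S(\one_{O_2}f)\bigr).
\]
On $O_2$ we get $PGf=g-Rg=f$. If $f$ is analytic on $O_i$, then so is $g$, and (b) follows from~\eqref{eq:kernel} and~\eqref{eq:E}. By (b) and Remark~\ref{rem:param}, $G$ sends bounded subsets of $\sha(\ol O_2)$ to bounded subsets of $\sha(K_2)$. This gives (c).
\end{proof}

\subsection{Pseudoconvexity is sufficient}\label{ss:suff}

For $K$ compact, let $\shn(K)$ be the kernel of $P$ in $\sha(K)$.

\begin{proposition}\label{pro:approx}
For each compact set $K$ there is a compact set $K'\supset K$ with the following property. For each compact set $K''\supset K'$ there is a bounded set $B\subset\shn(K)$ such that each bounded set $D\subset\shn(K')$ satisfies
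\[
D|_K\subset D'|_K+B
\]
for some bounded set $D'\subset\shn(K'')$.
\end{proposition}

\begin{proof}
(i) Choose open sets with $\widehat K\subset O_1\Subset U\Subset M$, and set $L=\ol U$. Let $w$ be a hyperfunction with compact support such that $\supp\tP w\subset L$. From each point of $\Sigma$ over $M\setminus\widehat L$ starts a half-bicharacteristic which avoids $L$ and leaves $\supp w$. Hence $w$ is analytic outside $\widehat L$. By Lemma~\ref{le:support}, there is a compact set $K'\supset L$ which contains the support of every such $w$.

Given $K''\supset K'$, choose an open set $O_2\Subset M$ containing $\widehat{K''}$, and let $G$ be given by Lemma~\ref{le:G} with $K_1=K$ and $K_2=K''$.

\spa
(ii) Each element of $\shn(K')$ is a limit in $L^2(U)$ of elements of $\shn(K'')$. Indeed, let $\varphi\in L^2(U)$ annihilate $\shn(K'')$, and extend $\varphi$ by zero. By Lemma~\ref{le:G}~(c), the formula $\langle w,f\rangle=\langle\varphi,Gf\rangle$ defines a hyperfunction $w$ supported by $\ol O_2$. For $a\in\sha(M)$ one has $a-GPa\in\shn(K'')$, so $\langle w,Pa\rangle=\langle\varphi,a\rangle$. Thus $\tP w=\varphi$, and $\supp w\subset K'$ by (i). For $h\in\shn(K')$ we get $\langle\varphi,h\rangle=\langle w,Ph\rangle=0$.

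\spa
(iii) Write $\spec(\delta)$ as a sum of two microfunctions, supported by the parts of the conormal bundle of the diagonal lying over $\ol O_1$ and over $M\setminus O_1$. Lift the first one to a kernel $\Lambda$ on $M$. For $h\in L^2(U)$ with $Ph=0$, set $a=\Lambda(\one_Uh)$. By~\eqref{eq:kernel}:
\begin{itemize}
\item $a$ is analytic outside $\ol O_1$, and $h-a$ is analytic on $O_1$;
\item if $h$ is analytic on $U$, then $a$ is analytic on $M$.
\end{itemize}
In particular, $Pa$ is analytic on $O_1$ and near $\partial O_2$. Set $Hh=a-GPa$, so that $PHh=0$ on $O_2$. By Lemma~\ref{le:G}~(b), $h-Hh=(h-a)+GPa$ is analytic near $K$. If $h$ is analytic on $U$, then $Hh$ is analytic near $K''$.

Both statements hold with a holomorphic parameter. By Remark~\ref{rem:param}, the first one shows that
\[
B=\{(h-Hh)|_K;\ h\in\shn(K'),\ \|h\|_{L^2(U)}\leq1\}
\]
is bounded in $\shn(K)$. The second one shows that $H$ sends bounded subsets of $\shn(K')$ to bounded subsets of $\shn(K'')$.

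\spa
(iv) Let $D\subset\shn(K')$ be bounded. It is precompact in $L^2(U)$. By (ii) there is a finite set $D_0\subset\shn(K'')$ such that each $h\in D$ is within distance $1$, in $L^2(U)$, of some $h_0\in D_0$. On $K$ we have
\[
h=\bigl(h_0+H(h-h_0)\bigr)+(1-H)(h-h_0).
\]
We may thus take $D'=D_0+H(D-D_0)$.
\end{proof}

The next argument is of a known type, due to Palamodov, Retakh and their successors (see~\cite[\S3.2]{We03} and~\cite{La04}). We give the details.

\begin{proof}[Proof of the sufficiency in Theorem~\ref{th:analytic}]
(i) Exhaust $M$ by nonempty connected compact sets $K_j$ such that $\Int K_{j+1}$ contains the set $K_j'$ of Proposition~\ref{pro:approx}. The restriction maps between the spaces $X_j=\shn(K_j)$ are injective, and we regard them as inclusions $X_{j+1}\subset X_j$. By a \emph{disc} we mean an absolutely convex compact set; each bounded subset of $X_j$ lies in a disc. Call a disc $C\subset X_j$ \emph{large} if each bounded subset of $X_{j+1}$ lies in $D+C$ for some disc $D\subset X_{j+2}$. Positive multiples of large discs are large. By Proposition~\ref{pro:approx}, each $X_j$ contains a large disc.

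\spa
(ii) We construct large discs $C_j\subset X_j$ with $C_{j+1}\subset C_j$. Suppose that $C_j$ is given, and let $B$ be a large disc of $X_{j+1}$. Then $B\subset D+C_j$ for a disc $D\subset X_{j+2}$. Set $C_{j+1}=C_j\cap(B+D)$. This is a disc of $X_{j+1}$, and $B\subset D+C_{j+1}$. Next, $D\subset D'+\frac12B$ for a disc $D'\subset X_{j+3}$. Hence $B\subset A+\frac12B$, where $A=D'+C_{j+1}$ is a disc of $X_{j+1}$. By iteration, $B\subset2A+2^{-k}B$ for all $k$. Since $A$ is closed, $\frac12B\subset D'+C_{j+1}$. As $\frac12B$ is large, so is $C_{j+1}$.

\spa
(iii) Let $f\in\sha(M)$. By Lemma~\ref{le:G} there are $u_j\in\sha(K_j)$ with $Pu_j=f$. Since $X_{j+1}\subset X_{j+2}+2^{-j}C_j$, we can correct them successively so that $u_{j+2}-u_{j+1}\in2^{-j}C_j$. For $j\geq i$ one has $C_j\subset C_i$, so the sequence converges in each $\sha(K_i)$. Its limit $u\in\sha(M)$ satisfies $Pu=f$.
\end{proof}

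\subsection{Pseudoconvexity is necessary}\label{ss:nec}

Let $\T=\R/2\pi\Z$, with coordinates $(t;\tau)$ on $T^*\T$. Let $O\subset M$ be open, and let $(u_k)_{k\in\Z}$ be distributions on $O$ such that $(e^{-\varepsilon|k|}u_k)_k$ is bounded for each $\varepsilon>0$. For $\chi\in C^\infty_c(O)$, the series $\sum\chi u_ke^{ikt}$ converges in $\shb_{\supp\chi\times\T}$, because the Fourier coefficients of an analytic function decay exponentially. Over an open set where $\chi=1$, its sum does not depend on $\chi$. We obtain a hyperfunction on $O\times\T$, denoted by $\sum u_ke^{ikt}$. This construction commutes with restriction to open subsets of $O$ and with $P$.

\begin{lemma}\label{le:fourier}
Let $F\in\shb(O\times\T)$ satisfy $\WF(F)\subset\{\tau\neq0\}$, and set $f_k=\frac1{2\pi}\int Fe^{-ikt}dt$. Then the $f_k$ are analytic, the family $(e^{-\varepsilon|k|}f_k)_k$ is bounded in $\sha(L)$ for each $\varepsilon>0$ and each compact $L\subset O$, and $F=\sum f_ke^{ikt}$.
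\end{lemma}

\begin{proof}
By (H3), the convolution in $t$ of $F$ with the analytic function $\frac1{2\pi}\sum e^{-\varepsilon|k|}e^{ikt}$ is analytic on $O\times\T$. Its Fourier coefficients are $e^{-\varepsilon|k|}f_k$, which gives the first two assertions. For $\chi\in C_c^\infty(O)$ the product $\chi F$ is defined, since $\tau=0$ on the wave front set of $\chi$. It has compact support and its Fourier coefficients are $\chi f_k$. Thus $\chi F$ and $\sum\chi f_ke^{ikt}$ are analytic functionals which agree on the functions $a(x)e^{ikt}$ with $a\in\sha(M)$. They are therefore equal.
\end{proof}

\begin{proof}[Proof of the necessity in Theorem~\ref{th:analytic}]
Suppose that $\widehat K$ is not compact for some compact set $K$. There are bicharacteristic arcs $\sigma_j$ with both ends over $K$, and interior points $(x_j;\xi_j)$ of $\sigma_j$, such that $x_j$ tends to infinity in $M$.

\spa
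(i) Choose open sets $K\subset O\Subset O_j\Subset M$ with $\pi(\sigma_j)\subset O_j$, and a decreasing basis $(V_j)$ of complex neighborhoods of $\ol O$. For $f\in\sha(M)$, set
\[
\|f\|_j=\inf\bigl\{\|u\|_{L^2(O_j)}+\|w\|_{\Ob(V_j)};\ Pu=f\text{ on }O_j,\ u=w\text{ on }O\bigr\}\in[0,\infty].
\]
This is a seminorm which may take the value $\infty$. By weak compactness and Montel's theorem, it is lower semicontinuous for convergence in $L^2(O_j)$. If $f\in P\sha(M)$, then $\|f\|_j<\infty$ for large $j$. We shall find $f$ such that $\|f\|_j=\infty$ for all $j$.

\spa
(ii) Let $\tilde\sigma_j$ be the lift of $\sigma_j$ to $S^*(M\times\T)$ through $\rho_j=(x_j,0;\xi_j,1)$. Let $w$ be the solution near $\rho_j$ given by Lemma~\ref{le:micro}~(b). Write $w=w_-+w_+$, with $w_\pm$ supported by the two closed half-arcs ending at $\rho_j$. Then $\varphi_j=Pw_+=-Pw_-$ is supported by $\{\rho_j\}$, and we extend it by zero. We claim that
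\begin{equation}\label{eq:obstruction}
\parbox{0.85\textwidth}{no microfunction $e$ defined near $\tilde\sigma_j$ with $Pe=\varphi_j$ vanishes near both ends of $\tilde\sigma_j$.}
\end{equation}
Indeed, by Lemma~\ref{le:micro}~(a), such an $e$ would vanish near each point of $\tilde\sigma_j\setminus\{\rho_j\}$. Near $\rho_j$, the microfunction $e-w_+$ would then be a solution whose support contains one open half-arc and misses the other. This contradicts the same lemma.

\spa
(iii) We choose representatives of the $\varphi_j$ uniformly. The sum $\sum_j\varphi_js^j$ is locally finite on $S^*(M\times\T\times\R)$. By (H1) it comes from a hyperfunction $\Phi(x,t,s)$. The covector dual to $s$ vanishes on $\WF(\Phi)$, so the Taylor coefficients $\Phi_j$ of $\Phi$ at $s=0$ are defined, and $\spec(\Phi_j)=\varphi_j$. Set $F_j=\Phi_j/j!$.

Let $L\subset M$ be compact, and choose $J$ such that $x_j\notin L$ for $j\geq J$. Then $\Phi-\sum_{j<J}\Phi_js^j$ is analytic near $L\times\T\times\{0\}$. By Lemma~\ref{le:bounded}~(c),
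\begin{equation}\label{eq:uniform}
(F_j)_{j\geq J}\text{ is bounded in }\sha(L\times\T).
\end{equation}
Lemma~\ref{le:fourier} applies to each $F_j$. Let $f_{j,k}\in\sha(M)$ be its Fourier coefficients.

\spa
(iv) For each $j$ there is $\varepsilon_j>0$ such that $\sup_ke^{-\varepsilon_j|k|}\|f_{j,k}\|_j=\infty$. Otherwise, there would be $u_k\in L^2(O_j)$ and $w_k\in\Ob(V_j)$, with norms $O(e^{\varepsilon|k|})$ for every $\varepsilon>0$, such that $Pu_k=f_{j,k}$ on $O_j$ and $u_k=w_k$ on $O$. By Lemma~\ref{le:fourier}, $u=\sum u_ke^{ikt}$ would satisfy $Pu=F_j$ on $O_j\times\T$.

The series $\sum_{k\geq0}w_k(z)e^{ikt}$ and $\sum_{k<0}w_k(z)e^{ikt}$ are holomorphic on $V_j\times\{\operatorname{Im}t>0\}$ and on $V_j\times\{\operatorname{Im}t<0\}$ respectively. The sum of their boundary values has its wave front set in $\{\xi=0\}$, and its Fourier coefficients are the $w_k$. By Lemma~\ref{le:fourier}, it is equal to $u$ on $O\times\T$. Hence $\spec(u)$ vanishes near both ends of $\tilde\sigma_j$, and $j!\spec(u)$ contradicts~\eqref{eq:obstruction}.

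\spa
(v) Set $g_{j,k}=e^{-\varepsilon_j|k|}f_{j,k}$. This double family is bounded in $\sha(L)$ for each compact set $L$: use~\eqref{eq:uniform} for $j\geq J$, and Lemma~\ref{le:fourier} for each $j<J$. Hence $f_c=\sum c_{j,k}g_{j,k}$ belongs to $\sha(M)$ for each $c\in\ell^1(\N\times\Z)$. For $j,r\in\N$, the set $\{c;\ \|f_c\|_j\leq r\}$ is closed and absolutely convex. By (iv) it is not a neighborhood of $0$, so its interior is empty. By Baire's theorem, some $c$ lies in none of these sets. Then $f_c\notin P\sha(M)$ by (i).
\end{proof}

The Main Theorem follows from Proposition~\ref{pro:domain} and Theorems~\ref{th:cauchy} and~\ref{th:analytic}.

\section{Lorentzian manifolds}

\subsection{Wave-type operators}

Let $(M,g)$ be a non-compact analytic spacetime, that is, a connected time-oriented analytic Lorentzian manifold. Let $P$ be a wave-type operator: its principal symbol is the dual metric. The bicharacteristics are the lifts of the inextendible null geodesics, and $P$ is strictly hyperbolic along spacelike hypersurfaces. Pseudoconvexity for $P$ is the usual null pseudoconvexity.

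\begin{theorem}\label{th:wave}
Assume that no inextendible null geodesic is contained in a compact set.
\begin{enumerate}[{\rm(a)}]
\item The operator $P$ is surjective on $\shb(M)$. It is surjective on $\sha(M)$ if and only if $M$ is null pseudoconvex.
\item Let $N$ be a closed analytic spacelike hypersurface. All hyperfunction Cauchy data on $N$ extend to global solutions of $Pu=0$ if and only if no null geodesic meets $N$ at two different values of its parameter.
\item If $N$ is moreover acausal, each hyperfunction solution of $Pu=0$ on the Cauchy development $D(N)$ extends to a solution on $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertions (a) and (b) are special cases of the Main Theorem. For (c), recall that $D(N)$ is open and that each inextendible null geodesic of $D(N)$ meets $N$. By (b), there is a global solution with the same Cauchy data as $u$. Its difference with $u$ vanishes near $N$, hence is analytic on $D(N)$ by Lemma~\ref{le:micro}~(a). Since each component of $D(N)$ meets $N$, the difference is zero.
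\end{proof}

The hypothesis holds in every strongly causal spacetime. In that case, null pseudoconvexity is equivalent to the Hausdorff property of the space of null geodesics, by a theorem of Low~\cite{Lo90}.

\begin{corollary}
On a strongly causal analytic spacetime, a wave-type operator is surjective on analytic functions if and only if the space of null geodesics is Hausdorff.
\end{corollary}

\subsection{Examples}

\begin{example}
The Kerr-star spacetime is the extension of a slowly rotating Kerr black hole through both horizons and to negative values of the radius. It contains closed timelike curves, but by a theorem of Sanzeni~\cite{Sa23} none of its null geodesics is contained in a compact set. Hence every wave-type operator on it is surjective on hyperfunctions.
\end{example}

\begin{example}
On the flat spacetime $(\R/\Z)\times\R^d$ with periodic time, every point lies on a closed timelike curve. Null geodesics project to straight lines of $\R^d$, so none is imprisoned and the spacetime is null pseudoconvex. Every wave-type operator on it is surjective both on hyperfunctions and on analytic functions.
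\end{example}

\begin{example}
Remove from the Minkowski space $\R^{1+d}$ the two spheres $\{t=\pm1,\ |x|=1\}$, and cut along the two open balls that they bound. Glue the lower side of each ball to the upper side of the other. The result is the Deutsch--Politzer spacetime, which is flat and has closed timelike curves. The function $x$ and the constant vector fields are globally defined, so no null geodesic is imprisoned. A future-directed curve cannot return to $\{t<-1\}$, so $N=\{t=-2\}$ is acausal. Hence all hyperfunction Cauchy data on $N$ extend to global solutions.
\end{example}

\begin{example}\label{exa:dist}
Let $M$ be the Minkowski plane minus the origin, $P=\partial_t^2-\partial_x^2$ and $N=\{t=0,\ x>0\}$. The function $\exp(1/(x-t))$ is an analytic solution on $D(N)=\{x>|t|\}$. It extends to $M$ as a hyperfunction solution, but it does not extend as a distribution. This spacetime is not null pseudoconvex, so $P$ is surjective on $\shb(M)$ and not on $\sha(M)$.
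\end{example}

\begin{remark}
When some bicharacteristics are trapped, the principal symbol no longer decides solvability. On $\T\times\R$, the operator $\partial_t+1$ is bijective on hyperfunctions and on analytic functions, its inverse being a convolution on $\T$, whereas $\partial_t$ is surjective on neither.
\end{remark}

\end{document}
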